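\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{a4wide}
\renewcommand{\theenumi}{\Roman{enumi}}

\newtheorem{neu}{}[section]
\newtheorem{Thm}[neu]{Theorem}
\newtheorem{Prop}[neu]{Proposition}
\newtheorem{Lemma}[neu]{Lemma}
\theoremstyle{remark}
\newtheorem{Rmk}[neu]{Remark}
\theoremstyle{definition}
\newtheorem{Def}[neu]{Definition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\HF}{\mathrm{HF}}
\newcommand{\CH}{\mathrm{CH}}
\newcommand{\OB}{\mathrm{OB}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\E}{\mathcal{E}}

\begin{document}

\title{Tight and Orderable Contact Structures on Almost Contact Manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
By a theorem of Borman, Eliashberg and Murphy, every almost contact structure on a closed manifold is homotopic to an overtwisted contact structure. We prove that in dimension at least $5$ it is also homotopic to a tight one. The tight structure can be chosen so that it has no positive loop of contactomorphisms and so that each of its Reeb flows has positive topological entropy. No symplectic filling is assumed.
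\end{abstract}
\maketitle

\section{Introduction}

In \cite{BEM}, Borman, Eliashberg and Murphy defined overtwisted contact structures in all dimensions and showed that they exist in every homotopy class of almost contact structures. The remaining contact structures are called \emph{tight}. In dimension three these need not exist: the Poincar\'e sphere with reversed orientation carries none \cite{EH}.

In higher dimensions, tight structures have come from fillings and from special geometry. Bowden, Crowley and Stipsicz \cite{BCS} proved that an almost contact manifold is Stein fillable exactly when a certain bordism class vanishes. That class can be nonzero, even for a homotopy $9$-sphere. Tight structures are also known on the solvmanifolds of \cite{MNW}, and on the product of any contact manifold with $T^2$ \cite{BGM,AZ}. Bowden, Gironella, Moreno and Zhou \cite{BGMZ} constructed tight non-fillable structures in great generality, on manifolds which already carry a tight one.

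Finer forms of rigidity have also been produced from fillings. Weigel \cite{Weigel} showed that a Liouville-fillable manifold of dimension at least $7$ has a contact structure without positive loops of contactomorphisms, which is therefore orderable in the sense of \cite{EP}. Under the same hypotheses, Alves and Meiwes \cite{AM} found contact structures all of whose Reeb flows have positive topological entropy. The overtwisted structures of \cite{BEM} are no substitute here, as they can fail to be orderable \cite{Hedicke}.

This leaves a basic question, which to our knowledge has remained open: does every almost contact manifold of dimension at least $5$ carry a tight contact structure? We show that it does.

\begin{Thm}\label{main}
Let $\zeta$ be an almost contact structure on a closed manifold $M$ of dimension at least $5$. Then $\zeta$ is homotopic to a contact structure $\xi$ with the following properties.
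\begin{enumerate}
\item $\xi$ is tight, and its contact homology is nonzero.
\item $\xi$ has no positive loop of contactomorphisms, so it is orderable.
\item The Reeb flow of every contact form for $\xi$ has positive topological entropy.
\end{enumerate}
\end{Thm}

Parts (II) and (III) remove the filling from the existence theorems of \cite{Weigel} and \cite{AM}, and extend them to dimension $5$. In particular (III) covers $S^5$, which is not treated in \cite{AM}.

The proof develops the method of \cite{Weigel}. There, one takes products with a surface (an annulus), so that its fundamental group makes Floer homology large. Weinstein handles then remove the fundamental group without losing the Floer homology. A positive loop is excluded because its periodicity would allow only linear growth. Our main observation is that surface factors can do a second job. If one is inserted at each level of an iterated open book, then \emph{every} closed Reeb orbit becomes non-contractible. In Section \ref{sec:hyper} we do this without changing the normal bordism class, and then remove the new topology by Weinstein handles.

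\begin{Prop}\label{prop:intro1}
Every closed connected almost contact manifold of dimension at least $5$ is the positive end of a Weinstein cobordism whose negative end is hypertight.
\end{Prop}

Such a cobordism can take the place of a filling. In Section \ref{sec:app} we deduce tightness from it, and carry out Weigel's comparison of growth rates inside it. The source of growth is a piece of a cotangent bundle which we call a \emph{free block} (Definition \ref{def:block}).

\begin{Prop}\label{prop:intro2}
The positive end of a Liouville cobordism with hypertight negative end satisfies \textup{(I)}. If the cobordism contains a free block, then it also satisfies \textup{(II)} and \textup{(III)}.
\end{Prop}

In Section \ref{sec:proof} we insert a free block by an end-connect sum, which finishes the proof of Theorem \ref{main}.

\subsection{Acknowledgements}
Besides \cite{Weigel}, we rely on several ideas of others. The hypertight manifolds below are spinal open books in the sense of \cite{LVW}, and the cobordisms leading to them are close to the Liouville sums of \cite{Avdek}. The surgery argument in Section \ref{sec:reverse} is that of \cite{BCS}. Its use to transport tightness from one manifold to another is taken from \cite{BGMZ}. Plumbing with a homology sphere, and bounding growth from below by means of products, are ideas of \cite{AM}. Hypertightness replaces fillability in Floer theory in \cite{AFM,CCD}. The new ingredient is Proposition \ref{prop:hyper}.

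\section{Preliminary Notions}

Contact structures are cooriented, and $M$ is a closed manifold of dimension $2n+1$.

\begin{Def}
An \emph{almost contact structure} on $M$ is a reduction of the structure group of $TM$ to $U(n)\times 1$. It determines a stable complex structure on $M$.
\end{Def}

\begin{Rmk}\label{rmk:stable}
Almost contact structures on an oriented $(2n+1)$-manifold, and almost complex structures on an oriented $(2n+2)$-manifold, are sections of bundles with fibre
\[
F_n=SO(2n+1)/U(n)=SO(2n+2)/U(n+1).
\]
The stabilization map $F_n\to SO/U$ is $(2n+1)$-connected. Hence two almost contact structures on a connected $M$ with homotopic stabilizations differ by connected sum with a stably trivial almost contact structure on $S^{2n+1}$.
\end{Rmk}

\begin{Def}
A \emph{Liouville cobordism from $M_-$ to $M_+$} is a compact exact symplectic manifold $(X,d\lambda)$ with $\partial X=M_-\sqcup M_+$, whose Liouville field points inward along the negative end $M_-$ and outward along the positive end $M_+$. A contact form is \emph{hypertight} if it has no contractible closed Reeb orbit, and a contact manifold is hypertight if it has such a form. A \emph{positive loop} is a smooth family of contactomorphisms $\gamma^t$, $t\in\R/\Z$, with $\gamma^0=\mathrm{Id}$ and with positive contact Hamiltonian.
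\end{Def}

We recall the contact open book of a Liouville domain $(P,\lambda)$ and an exact symplectomorphism $\varphi$ which is the identity near $B=\partial P$. The mapping torus $E=P\times[0,1]/(x,1)\sim(\varphi(x),0)$ carries the form
\begin{equation}\label{eq:beta}
\beta=\lambda+\chi(t)(\varphi^*\lambda-\lambda),
\end{equation}
where $\chi=0$ near $t=0$ and $\chi=1$ near $t=1$. Let $\sigma$ be a Liouville form on a disc $D$, and identify $\partial D$ with $\R/\Z$. For large $c$, the form $\beta+c\sigma$ is contact on $E$ and on $B\times D$, where we put $\beta=\lambda$. Gluing these two pieces and rounding the corner transversally to the Liouville field gives a contact manifold $\OB(P,\varphi)$.

We use the following results.

\begin{Thm}\label{thm:quoted}\leavevmode
\begin{enumerate}
\item \cite{BEM} Every almost contact structure on a closed manifold is homotopic to a contact structure.
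\item \cite{Giroux,Giroux2,HH} Every closed connected contact manifold of dimension at least $3$ is contactomorphic to some $\OB(P,\varphi)$.
\item \cite[Theorem 13.1]{CE} Let $V$ be an almost complex cobordism of dimension $2n+2\geq6$, built on its negative end by handles of index at most $n+1$. Suppose that near the negative end the almost complex structure is compatible with the symplectization of a contact form. Then this symplectization extends to a Weinstein structure on $V$ in the given almost complex homotopy class.
\item \cite[Theorem 1.2]{BCS} For $n\geq2$, every stably trivial almost contact structure on $S^{2n+1}$ is induced by a Weinstein filling.
\end{enumerate}
\end{Thm}

\subsection{Contact homology}\label{sec:CH}
Pardon \cite{Pardon} associates to a nondegenerate contact form a unital differential $\Q$-algebra, which is free supercommutative on the good closed Reeb orbits. Its homology $\CH$ depends only on the contact structure. A Liouville cobordism induces a unital map of differential algebras from its positive end to its negative end. The differential and these maps are virtual counts of holomorphic buildings of genus zero with one positive puncture, and a count is zero when no such building exists. In particular they do not increase action. Overtwisted contact manifolds have $\CH=0$ \cite{BvK,CMP}.

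\subsection{Floer cohomology in a cobordism}
Let $X$ be a Liouville cobordism from $M'$ to $M$, and suppose that $\alpha'=\lambda|_{M'}$ is hypertight. Complete $X$ to $\hat X$ by attaching $((-\infty,0]\times M',e^s\alpha')$ and $([1,\infty)\times M,r\alpha)$. A properly embedded exact Lagrangian $K\subset\hat X$ is \emph{admissible} if it avoids $(-\infty,0]\times M'$ and is, outside a compact set, the cylinder over a Legendrian $\partial K\subset M$. Closed Lagrangians may carry local systems of $\Z_2$-vector spaces, of any rank.

\begin{Prop}\label{prop:floer}
For admissible $K,K'$ with $\partial K\cap\partial K'=\varnothing$ there are Floer cohomology groups $\HF(K,K')$ over $\Z_2$ with the following properties.
\begin{itemize}
\item[(F1)] If $K$ and $K'$ are transverse and carry no local systems, then $\dim\HF(K,K')\leq\#(K\cap K')$.
\item[(F2)] There are associative products $\HF(K,K')\otimes\HF(K',K'')\to\HF(K,K'')$ when the three boundaries are pairwise disjoint.
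\item[(F3)] Exact isotopies during which the boundaries stay disjoint induce isomorphisms. These respect products and depend only on the homotopy class of the isotopy.
\item[(F4)] An exact isotopy from $K'$ to $K$ which is positive at infinity determines a class in $\HF(K,K')$. For closed $K''$, multiplication by this class is the isomorphism $\HF(K',K'')\to\HF(K,K'')$ of \textup{(F3)}.
\end{itemize}
\end{Prop}

\begin{proof}
When $M'$ is empty this is \cite[\S\S3.2--3.3]{GPS}, with local systems as in \cite{Abouzaid}. All the curves used there are holomorphic discs with boundary punctures and with an a priori bound on area. In our setting we use almost complex structures which agree on $(-\infty,0]\times M'$ with one fixed cylindrical structure adapted to $\alpha'$. This does not obstruct transversality, since the boundary of each disc lies outside that region. By Lemma \ref{lem:confine}, discs of bounded area reach only a bounded depth in the negative end. The compactness arguments, and with them the constructions, therefore apply unchanged.
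\end{proof}

\section{Hypertight Cobordisms}\label{sec:hyper}

Throughout this section $\Sigma$ is a torus with an open disc removed, $D$ is a closed disc in its interior, and $S=\Sigma\setminus\operatorname{int}D$. We fix three further objects:
\begin{itemize}
\item a Liouville form $\sigma$ on $\Sigma$ whose Liouville field points out of $D$ and out of $\Sigma$;
\item a smooth retraction $\vartheta\colon S\to\partial D=\R/\Z$ which restricts to an orientation preserving diffeomorphism on $\partial\Sigma$;
\item a map $\kappa\colon\Sigma\to\Sigma$ which is homotopic to the identity and constant on $D$.
\end{itemize}
The map $\vartheta$ represents the class dual to an arc joining $\partial D$ to $\partial\Sigma$. The features of $\Sigma$ that matter are that $T\Sigma$ is trivial and that $\partial\Sigma$ has infinite order in $\pi_1(\Sigma)$.

\subsection{Making every Reeb orbit non-contractible}

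\begin{Prop}\label{prop:hyper}
Let $(M,\xi)$ be a closed contact manifold of dimension $2n+1\geq1$. There is a Liouville cobordism $(C,\lambda_C)$ from $(M,\xi)$ to a contact manifold $M'$, together with
\begin{itemize}
\item[(a)] a retraction $p\colon C\to M$ and an isomorphism of complex vector bundles $TC\cong p^*(TC|_M)$ which is the identity over $M$;
\item[(b)] a map $f\colon C\to\Sigma^{n+1}$, constant on $M$, which sends every closed Reeb orbit of $\lambda_C|_{M'}$ to a non-contractible loop.
\end{itemize}
In particular, $\lambda_C|_{M'}$ is hypertight.
\end{Prop}

\begin{proof}
We argue by induction on $n$, treating the components of $M$ separately. If $n=0$, then $M=\partial D$, and we take $C=S$, $\lambda_C=\sigma$, $p=\vartheta$ and $f=\kappa$.

Let $n\geq1$, and write $M=\OB(P,\varphi)$ with $B=\partial P$. The inductive hypothesis gives a cobordism $Q$ from $B$ to some $B'$, with maps $p_Q$ and $f_Q$. Multiply its Liouville form by a large constant and insert a piece of the symplectization of $B$. We can then glue it to $P$, obtaining a Liouville domain $(P',\lambda)$ with $P'=P\cup Q$. Write $\alpha_{B'}=\lambda|_{B'}$, and extend $\varphi$ by the identity over $Q$.

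\medskip\noindent\underline{The cobordism.}
Let $E'=E\cup(Q\times\R/\Z)$ be the mapping torus of $\varphi$ on $P'$, with the form $\beta$ of \eqref{eq:beta}. Define
\[
C=\vartheta^*E\ \cup_{B\times S}\ (Q\times\Sigma),\qquad \lambda_C=\beta+c\,\sigma .
\]
Here $\vartheta^*E\to S$ is the pullback bundle, and $\beta$ denotes the pullback of $\beta$ on $\vartheta^*E$ and the form $\lambda$ on $Q\times\Sigma$. These agree near $B\times S$. Thus $C$ maps to $\Sigma$, with fibre $P'$ over $S$ and fibre $Q$ over the interior of $D$.

The form $\beta$ is locally pulled back from a manifold of dimension at most $2n+1$, so
\[
(d\lambda_C)^{n+1}=(n+1)\,c\,d\sigma\wedge(d\beta)^n>0 .
\]
The boundary of $C$ has two parts, each consisting of two faces:
\[
\partial_-C=(B\times D)\cup E|_{\partial D},\qquad \partial_+C=(B'\times\Sigma)\cup E'|_{\partial\Sigma}.
\]
Near $Q\times\Sigma$ the Liouville field is the sum of those of $\lambda$ and $\sigma$. It therefore points into $C$ along $B\times D$ and out of $C$ along $B'\times\Sigma$. On the two mapping torus faces, $(\beta+c\sigma)\wedge(d\beta)^n>0$ for large $c$. This says that the Liouville field points into $C$ over $\partial D$ and out of $C$ over $\partial\Sigma$.

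Both corners lie in the region where $\lambda_C$ is a sum, and we round them there. Then $C$ is a Liouville cobordism, and $\partial_-C$ is $\OB(P,\varphi)=M$ by definition. Put $M'=\partial_+C$.

\medskip\noindent\underline{The Reeb orbits.}
Near the corner of $\partial_+C$, use collar coordinates in which
\[
\lambda_C=u\,\alpha_{B'}+c\,v\,d\theta,\qquad u,v\leq1,
\]
where $\theta$ is a coordinate on $\partial\Sigma$. Round the corner along an embedded curve $(u(\tau),v(\tau))$ with $u'\leq0\leq v'$, running from the line $u=1$ to the line $v=1$. If $R_{B'}$ is the Reeb field of $\alpha_{B'}$, the Reeb field of $M'$ has the following form.
\begin{itemize}
\item On $B'\times\Sigma$ it is $R_{B'}$.
\item On the rounded corner it is a positive multiple of $c\,v'R_{B'}-u'\partial_\theta$. In particular it preserves $\tau$.
\item On $E'|_{\partial\Sigma}$ it spans the kernel of $d\beta$, which is transverse to the fibres.
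\end{itemize}
Each of these regions is invariant. A closed Reeb orbit of $M'$ is consequently of one of two kinds. Either it is a closed Reeb orbit of $B'$ lying over a single point of $\Sigma$, or its projection to $\Sigma$ winds a nonzero number of times around a circle parallel to $\partial\Sigma$.

\medskip\noindent\underline{The maps $f$ and $p$.}
The rounding plays no role here and we ignore it. Define $f=(f_1,f_2)\colon C\to\Sigma^n\times\Sigma$ as follows. The map $f_1$ is $f_Q$ on $Q\times\Sigma$, and it is the constant $f_Q(B)$ on $\vartheta^*E$. The map $f_2$ is the projection to $\Sigma$ followed by $\kappa$. Both are constant on $\partial_-C$. Orbits of the first kind have non-contractible image under $f_1$, by induction. Orbits of the second kind have non-contractible image under $f_2$. This proves (b).

Extend $\vartheta$ by the identity to a retraction $\bar\vartheta\colon\Sigma\to D$. Let $p$ be $p_Q\times\bar\vartheta\colon Q\times\Sigma\to B\times D$ on the second piece of $C$, and the natural map $\vartheta^*E\to E$ on the first. The two definitions agree on $B\times S$, and $p$ is a retraction onto $M$.

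As a symplectic vector bundle, $TC$ is the sum of the vertical tangent bundle and the pullback of $T\Sigma$. The latter is trivial. The former is pulled back by $p$: this is tautological on $\vartheta^*E$, and it is the inductive hypothesis on $Q\times\Sigma$. The two identifications agree on $B\times S$, because the isomorphism for $Q$ is the identity over $B$. This proves (a).
\end{proof}

\subsection{Turning the cobordism around}\label{sec:reverse}

The cobordism $C$ points in the wrong direction for our purposes. Property (a) allows us to replace it by one pointing the other way. The following is Proposition \ref{prop:intro1}.

\begin{Prop}\label{prop:reverse}
Let $(M,\zeta)$ be a closed connected almost contact manifold of dimension $2n+1\geq5$. There is a Weinstein cobordism $(X,\lambda)$ from some $M'$ to $M$ such that $\lambda|_{M'}$ is hypertight and $\ker\lambda|_M$ is homotopic to $\zeta$.
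\end{Prop}

\begin{proof}
Choose a contact structure homotopic to $\zeta$, by Theorem \ref{thm:quoted}(I). Apply Proposition \ref{prop:hyper} to it, and put $\eta=TC|_M$ and $\alpha'=\lambda_C|_{M'}$.

Let $V$ be $C$ with the opposite orientation, viewed as a cobordism from $M'$ to $M$. Give $TV\oplus\R^2$ the complex structure $J_C\oplus(-i)$, where $J_C$ is compatible with $d\lambda_C$. By (a), this complex bundle is isomorphic to $p^*\eta\oplus\C$. Along either end it is the sum of the contact distribution and $(\R^4,i\oplus(-i))$. The first plane of $\R^4$ is spanned by the Liouville and Reeb fields of $C$. Since $i\oplus(-i)$ is homotopic to $(-i)\oplus i$, this is the stable complex structure determined by the contact structure when the Liouville direction is reversed. So $V$ is a stably complex cobordism from $(M',\ker\alpha')$ to $(M,\zeta)$, whose stable tangent bundle is pulled back by $p\colon V\to M$.

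By surgery below the middle dimension \cite[Theorem 1.2]{WallBook}, performed in the interior of $V$, we may assume that $p$ is $(n+1)$-connected. The bundle data, and hence the stable complex structure, are carried along. Since $p$ is still a retraction, the inclusion $M\to V$ now induces isomorphisms on $\pi_j$ for $j\leq n$. Thus $(V,M)$ is $n$-connected.

Wall's theorem \cite{WallConn} says that a cobordism of dimension $m$ which is $j$-connected relative to one end, with $j\leq m-4$, has a handle decomposition on that end without handles of index at most $j$. It applies because $n\leq(2n+2)-4$. Dually, $V$ is built on $M'$ by handles of index at most $n+1$.

By Remark \ref{rmk:stable}, the stable complex structure of $V$ is then represented by an almost complex structure which is compatible with the symplectization of $\alpha'$ near $M'$. Theorem \ref{thm:quoted}(III) makes $V$ a Weinstein cobordism with negative end $(M',\alpha')$. The contact structure $\xi_1$ at its positive end has the same stabilization as $\zeta$. By Remark \ref{rmk:stable} again, $\zeta$ is homotopic to $\xi_1\#\zeta_1$ with $\zeta_1$ a stably trivial structure on the sphere. Join a Weinstein filling of $\zeta_1$, given by Theorem \ref{thm:quoted}(IV), to $V$ by a $1$-handle. The result is $X$.
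\end{proof}

\section{Applications}\label{sec:app}

In this section $(X,\lambda)$ is a Liouville cobordism from $M'$ to $(M,\xi)$, and $\alpha'=\lambda|_{M'}$ is hypertight. (If only the contact structure on $M'$ is hypertight, this is arranged by attaching a piece of its symplectization.) Propositions \ref{prop:tight}, \ref{prop:loop} and \ref{prop:entropy} together prove Proposition \ref{prop:intro2}.

\begin{Prop}\label{prop:tight}
$\CH(M,\xi)\neq0$. In particular, $\xi$ is tight.
\end{Prop}

\begin{proof}
There is a unital map $\CH(M)\to\CH(M')$, so it suffices to show that $\CH(M')\neq0$. Some care is needed because $\alpha'$ is degenerate.

Suppose that $\CH(M')=0$. Fix a nondegenerate contact form $\alpha_0>2\alpha'$ on $M'$. In its algebra we have $1=\partial x$, where $x$ is a combination of monomials of action at most some $T$. Let $\alpha_1<\alpha_0$ be a nondegenerate form which is $C^\infty$-close to $\alpha'$. By the Arzel\`a--Ascoli theorem, we may assume that $\alpha_1$ has no contractible closed Reeb orbit of action at most $T$.

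The cobordism map from $\alpha_0$ to $\alpha_1$ gives $1=\partial y$ in the algebra of $\alpha_1$, with $y$ of action at most $T$. By the Leibniz rule, the differential of some single orbit of action at most $T$ then has a nonzero constant term. That orbit bounds a holomorphic building of genus zero with no other puncture. It is therefore contractible, which is a contradiction.
\end{proof}

We turn to growth.

\begin{Def}\label{def:block}
A \emph{free block} in a Liouville cobordism or domain $X$ consists of
\begin{itemize}
\item a closed connected exact Lagrangian $N$ in the interior of $X$, and an open set $U\subset N$;
\item an embedding of $D^*N|_U$ in $X$ which preserves Liouville forms, meets $N$ exactly in its zero section $U$, and sends $S^*N|_U$ into the positive end of $X$;
\item two loops in $U$, based at a point $q$, whose classes $b_1,b_2$ freely generate a semigroup in $\pi=\pi_1(N,q)$.
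\end{itemize}
\end{Def}

Assume from now on that $X$ contains a free block. The completed fibres $L_x$, $x\in U$, are admissible Lagrangians. Put $L=L_q$ and $\Lambda=\partial L$.

Let $\G$ be the group of homotopy classes, with fixed endpoints, of Hamiltonian isotopies of $\hat X$ which start at the identity, are stationary on the negative end, and commute with the Liouville flow for large $r$. Every contact isotopy of $M$ lifts to such an isotopy by cutting off its Hamiltonian. We call a path in $\G$ \emph{positive} if it induces a positive path of contactomorphisms of $M$.

Put $A=\Z_2[\pi]$. Let $\E$ denote $N$ with the local system given by its universal cover. The fibres are free $A$-modules of rank one, with $\pi$ acting by deck transformations. Since $L\cap N=\{q\}$, we have $\HF(L,\E)=A$. For $g\in\G$, property (F3) then identifies $\HF(gL,\E)$ with $A$. If $g\Lambda\cap g'\Lambda=\varnothing$, the product defines a linear map
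\[
\HF(gL,g'L)\longrightarrow\operatorname{Hom}_A\big(\HF(g'L,\E),\HF(gL,\E)\big)=A .
\]
Let $V(g,g')\subset A$ be its image. The dimension of this space plays the role of the rank of the limiting map in \cite{Weigel}. Whenever the Legendrians involved are pairwise disjoint, (F2) and (F4) give
\begin{gather}
V(g,g')\,V(g',g'')\subset V(g,g''),\label{eq:mult}\\
1\in V(g,g')\quad\text{if there is a positive path from $g'$ to $g$}.\label{eq:unit}
\end{gather}

Moving $x$ around either of the two loops moves $L_x$ through admissible Lagrangians back to $L$. Extend these motions to elements $\psi_1,\psi_2\in\G$, so that $\psi_iL=L$. Each $L_x$ meets $N$ transversally in the single point $x$. Hence $\psi_i$ acts on $\HF(L,\E)$ by parallel transport. With a suitable choice of direction for the loops, this gives
\begin{equation}\label{eq:shift}
V(g,g'\psi_i)=V(g,g')\,b_i^{-1}.
\end{equation}

\begin{Lemma}\label{lem:growth}
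Let $\gamma^t$, $t\in\R$, be a lift to $\G$ of a positive loop or of a Reeb flow. There is an integer $j>0$ with the following property. If $t_{i+1}-t_i\geq j$ for $0\leq i<k$, and the Legendrians $\gamma^{t_0}\Lambda,\dots,\gamma^{t_k}\Lambda$ are pairwise disjoint, then
\[
\dim V(\gamma^{t_k},\gamma^{t_0})\geq2^k .
\]
\end{Lemma}

\begin{proof}
Let $\psi$ be $\psi_1$ or $\psi_2$, represented by an isotopy $\psi^\tau$, $\tau\in[0,1]$. For $t<t'$, the path
\[
\tau\longmapsto\gamma^{t+\tau(t'-t)}\,\psi^{1-\tau}
\]
joins $\gamma^t\psi$ to $\gamma^{t'}$. In both cases the conformal factors of the contactomorphisms $\gamma^t$ are bounded uniformly in $t$, and their contact Hamiltonian is at least some $h_0>0$. So the contact Hamiltonian of this path is at least $(t'-t)h_0-c_0$, where $c_0$ does not depend on $t$ or $t'$. Choose $j>c_0/h_0$.

By \eqref{eq:unit} and \eqref{eq:shift}, each $V(\gamma^{t_{i+1}},\gamma^{t_i})$ contains $b_1$ and $b_2$. By \eqref{eq:mult}, $V(\gamma^{t_k},\gamma^{t_0})$ contains all words of length $k$ in $b_1,b_2$. These are $2^k$ distinct elements of $\pi$, so they are linearly independent in $A$.
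\end{proof}

\begin{Prop}\label{prop:loop}
$(M,\xi)$ has no positive loop of contactomorphisms.
\end{Prop}

\begin{proof}
Suppose that $\gamma$ is one. It moves $\Lambda$ transversally to $\xi$, so there is $\delta\in(0,1)$ such that the Legendrians $\gamma^t\Lambda$, $-\delta\leq t\leq0$, are pairwise disjoint. Put $L'=\gamma^{-\delta}L$. Lemma \ref{lem:growth}, with $t_i=ij-\delta(k-i)/k$, gives
\begin{equation}\label{eq:lower}
\dim\HF(\gamma^{jk}L,L')\geq2^k\qquad\text{for all }k\geq1 .
\end{equation}

We now use periodicity to count generators, as in \cite{Weigel}. After a compactly supported perturbation of $L'$, and after enlarging $X$ inside $\hat X$, we may assume that $L$ and $L'$ are transverse and are disjoint cylinders in $\{r\geq1\}$. Put $\nu_0=\#(L\cap L')$.

Lift one period of $\gamma$ by a Hamiltonian which vanishes near $\{r\leq1\}$, and call the result $g_0$. Because $\gamma$ is a loop, the time-one map of $g_0$ is supported in a shell $\{1<r<\rho\}$. Perturb $g_0$ inside this shell so that $g_0L$ meets $L'$ transversally there, say in $\nu$ points. Let $g_i$ be the conjugate of $g_0$ by the Liouville flow whose time-one map is supported in $\{\rho^i<r<\rho^{i+1}\}$.

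Each $g_i$ is again a lift of one period of $\gamma$. Hence $g_0\cdots g_{m-1}L$ differs from $\gamma^mL$ by a compactly supported Hamiltonian isotopy. It meets $L'$ transversally, in $\nu_0$ points of $X$ and in $\nu$ points of each of the first $m$ shells. By (F1) and (F3),
\[
\dim\HF(\gamma^mL,L')\leq\nu_0+m\nu .
\]
For $m=jk$ and large $k$, this contradicts \eqref{eq:lower}.
\end{proof}

The passage from Floer homology to volume growth in the next proof is that of \cite{MS,AM}.

\begin{Prop}\label{prop:entropy}
Every Reeb flow on $(M,\xi)$ has positive topological entropy.
\end{Prop}

\begin{proof}
Let $\gamma^t$ be the Reeb flow of a contact form $\alpha$, and fix a small $\delta>0$. Choose a smooth family $g_z\in\G$, with $z$ in a compact ball $Z\subset\R^m$, such that $(z,y)\mapsto g_z(y)$ is a submersion $Z\times\Lambda\to M$. We take it close to a generic compactly supported perturbation of a lift of $\gamma^{-\delta}$. If $Z$ is small, then $g_z\Lambda$ is disjoint from $\Lambda$, there is a positive path from $g_z$ to the identity, and $g_zL$ meets $L$ transversally in a fixed number $\nu_0$ of points.

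After multiplying $\alpha$ by a constant, we may write $\lambda=r\alpha$ on a region $\{r\geq1\}$ in which all these Lagrangians are cylinders. Lift $\gamma^t$ by a Hamiltonian $H(r)$ which vanishes for $r\leq1$, is strictly convex on $(1,2)$, and has slope $1$ for $r\geq2$. Put
\[
n_z(T)=\#\{(t,y)\in[0,T]\times\Lambda:\ \gamma^t(y)\in g_z\Lambda\}.
\]
Fix $T$. By Sard's theorem, for almost every $z$ the Lagrangians $\gamma^TL$ and $g_zL$ are disjoint at infinity and meet transversally in $\nu_0+n_z(T)$ points.

The lengths of the Reeb chords of $\Lambda$ form a set of measure zero. We can therefore choose $0=t_0<t_1<\cdots$ with $j\leq t_{i+1}-t_i\leq j+1$ and with the $\gamma^{t_i}\Lambda$ pairwise disjoint. Lemma \ref{lem:growth}, together with \eqref{eq:mult} and \eqref{eq:unit}, gives
\[
2^k\leq\dim V(\gamma^{t_k},g_z)\leq\nu_0+n_z(t_k)\qquad\text{for almost every }z .
\]
On the other hand, since $Z\times\Lambda\to M$ is a submersion, the area formula gives
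\[
\int_Zn_z(T)\,dz\leq c_1\int_0^T\operatorname{vol}(\gamma^t\Lambda)\,dt,
\]
with $c_1$ independent of $T$. Hence $\limsup_{t\to\infty}\frac1t\log\operatorname{vol}(\gamma^t\Lambda)\geq\frac{\log2}{j+1}$. By Yomdin's theorem \cite{Yomdin}, this is a lower bound for the topological entropy.
\end{proof}

\section{Proof of the Main Result}\label{sec:proof}

Propositions \ref{prop:reverse} and \ref{prop:tight} already give a tight contact structure in every almost contact class. For the remaining statements we need a free block which can be inserted without changing the manifold.

\begin{Lemma}\label{lem:W}
For every $n\geq2$ there is a Weinstein domain $W$ of dimension $2n+2$ which contains a free block and whose boundary is a homotopy sphere.
\end{Lemma}

\begin{proof}
Let $N_0$ be a homology $(n+1)$-sphere whose fundamental group is the binary icosahedral group $I$. For $n=2$ take the Poincar\'e sphere. For $n\geq3$ take the boundary of the product of the punctured Poincar\'e sphere with $D^{n-1}$. Put $N=N_0\#N_0$, so that $\pi_1(N)=I*I$.

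Choose elements $a_1,a_2$ of order at least $3$, one in each free factor. Represent them by knots in the two summands, and join the knots by an arc which crosses the separating sphere once. Let $U$ be an open regular neighbourhood of the resulting graph. By the normal form in a free product, $b_1=a_1a_2$ and $b_2=a_1a_2^{-1}$ freely generate a semigroup. Both are represented by loops in $U$.

We claim that there is a surjection $\varpi$ from $\pi_1(N\setminus U)$ to a finitely generated free group $F$, which induces an isomorphism on $H_1$ and whose kernel normally generates $\pi_1(N)$. If $n\geq3$, then $\pi_1(N\setminus U)=\pi_1(N)$ is perfect, and we take $F$ trivial. If $n=2$, then $N\setminus U$ is the boundary connected sum of the two knot exteriors. We let $\varpi$ be the free product of their abelianizations, with $F=\Z*\Z$. The meridians map to the generators of $F$ and are trivial in $\pi_1(N)$, which proves the claim.

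Let $W_1$ be the Weinstein plumbing of $D^*N$ and seven copies of $D^*S^{n+1}$ along the $E_8$ tree, with the plumbing taking place away from $\overline U$. Its reduced homology is concentrated in degree $n+1$. Its intersection form is unimodular: it is $\pm E_8$ if $n+1$ is even, and if $n+1$ is odd it is the skew form of a tree with a perfect matching. All further handles will be attached in the complement $Y_1$ of $S^*N|_{\overline U}$ in $\partial W_1$, or in what this complement becomes after surgery. The free block is thus preserved. Note that $\pi_1(Y_1)=\pi_1(N\setminus U)$.

Attach Weinstein $2$-handles along isotropic circles $\ell_1,\dots,\ell_d\subset Y_1$ which normally generate $\ker\varpi$. Choose the framings so that the first Chern class remains zero. The resulting domain $W_2$ is simply connected, and $H_2(W_2)=\Z^d$. The surgeries turn $Y_1$ into an open subset $Y_2\subset\partial W_2$ with $\pi_1(Y_2)=F$.

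Each $\ell_i$ is null-homologous in $Y_1$, so $H_2(Y_2)\to H_2(W_2)$ is onto. Since $H_2(F)=0$, Hopf's theorem shows that every class in $H_2(Y_2)$ is spherical. A basis of $H_2(W_2)$ is therefore represented by $2$-spheres in $Y_2$. The contact structure is trivial over them, as $c_1=0$. By the $h$-principle for isotropic immersions and general position \cite[Chapter 7]{CE}, we may take them to be disjoint, embedded and isotropic, with trivial conformal symplectic normal bundles. Attach Weinstein $3$-handles along them, and call the result $W$.

Then $W$ is simply connected, and it has the homology and intersection form of $W_1$. Its boundary is simply connected too, because all handles have index at most $n+1$. Hence $\partial W$ is a homotopy sphere.
\end{proof}

We restate Theorem \ref{main} and complete its proof.

\begin{Thm}
Every almost contact structure $\zeta$ on a closed manifold $M$ of dimension at least $5$ is homotopic to a tight contact structure with nonzero contact homology, which has no positive loop and all of whose Reeb flows have positive topological entropy.
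\end{Thm}

\begin{proof}
We may assume that $M$ is connected. Let $W$ be as in Lemma \ref{lem:W}, with contact boundary $(Y,\xi_Y)$, and put $M_0=M\#(-Y)$. By the h-cobordism theorem, $M_0\#Y$ is diffeomorphic to $M$ by a map which is the identity outside a ball.

Reversing the coorientation of $\xi_Y$ gives an almost contact structure on $-Y$. Let $\zeta_0$ be its connected sum with $\zeta$. Then $\zeta_0\#\xi_Y$ agrees with $\zeta$ outside a ball, so the two differ by an element of $\pi_{2n+1}(F_n)$. We cancel this element by changing $\zeta_0$ in a ball. Now $\zeta_0\#\xi_Y$ is homotopic to $\zeta$.

Let $X_0$ be the cobordism which Proposition \ref{prop:reverse} provides for $(M_0,\zeta_0)$. Join $W$ to the positive end of $X_0$ by a Weinstein $1$-handle, attached away from $S^*N|_{\overline U}$. The result is a Weinstein cobordism with hypertight negative end, and it contains a free block. Its positive end is $M$, with a contact structure homotopic to $\zeta$. Propositions \ref{prop:tight}, \ref{prop:loop} and \ref{prop:entropy} apply to it. Orderability follows from the criterion of \cite{EP}, which requires only the absence of contractible positive loops.
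\end{proof}

\appendix
\section{Holomorphic discs and a hypertight negative end}

Let $\hat X$ be the completion of a Liouville cobordism whose negative end $(M',\alpha')$ is hypertight. Fix an $\R$-invariant almost complex structure $J_0$ on $\R\times M'$ which sends $\partial_s$ to the Reeb field and restricts to a $d\alpha'$-compatible structure on $\ker\alpha'$. We consider compatible almost complex structures on $\hat X$, possibly domain dependent, which equal $J_0$ on $\{s\leq0\}$. The following is a form of Hofer's bubbling argument \cite{Hofer}. It does not require $\alpha'$ to be nondegenerate.

\begin{Lemma}\label{lem:confine}
For every $a>0$ there is $s_a<0$ with the following property. Let $w$ be a holomorphic map to $\hat X$ from a disc with boundary punctures, with $\int w^*d\lambda\leq a$. Suppose that its boundary and its limits at the punctures lie outside $\{s<0\}$. Then $w$ avoids $\{s<s_a\}$.
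\end{Lemma}

\begin{proof}
Suppose that $w$ meets $\{s<-1\}$. Choose a regular value $s_0\in(-1,0)$ of $s\circ w$, and let $\Omega$ be the component of $\{s\circ w\leq s_0\}$ containing a point where $s\circ w$ is smallest. It is a compact surface in the interior of the domain. On $\Omega$ the function $h=s\circ w-s_0$ satisfies
\begin{equation}\label{eq:CR}
w^*\alpha'=h_x\,dy-h_y\,dx,\qquad w^*d\alpha'=\Delta h\,dx\wedge dy\geq0 .
\end{equation}

We claim that $\Omega$ is a disc. If not, one of its boundary circles bounds a disc $\Omega'$ on the side opposite to $\Omega$. The outward normal derivative of $h$ along $\partial\Omega'$ is negative. By \eqref{eq:CR}, $\int_{\partial\Omega'}w^*\lambda<0$. This contradicts Stokes' theorem, since $w^*d\lambda\geq0$ on $\Omega'$.

Identify $\Omega$ conformally with the unit disc, so that $h$ takes its minimum at $0$. By Stokes' theorem,
\[
\int_\Omega w^*d\alpha'=\int_{\partial\Omega}w^*\alpha'=e^{-s_0}\int_\Omega w^*d\lambda\leq e\,a .
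\]
The same bound holds for $\int_\Omega w^*d(\phi(s)\alpha')$ whenever $\phi\colon\R\to[0,1]$ is nondecreasing. In other words, the Hofer energy of $w|_\Omega$ is at most $e\,a$. Since $h$ vanishes on $\partial\Omega$, Green's formula gives
\[
-h(0)=\frac1{2\pi}\int_\Omega\log\frac1{|z|}\;w^*d\alpha'\ \leq\ c_2\sup_{|z|\leq1/2}|dw|^2+e\,a .
\]
Here $|dw|$ is measured in a fixed $\R$-invariant metric on $\R\times M'$, and $c_2$ does not depend on $w$.

If the lemma were false, there would thus be a sequence of $J_0$-holomorphic discs in $\R\times M'$ with bounded Hofer energy and with unbounded gradient on $\{|z|\leq1/2\}$. Rescaling and translating in $\R$ would produce a nonconstant $J_0$-holomorphic plane of finite energy. By \cite[Theorem 31]{Hofer}, the images of suitable large circles under such a plane converge in $M'$ to a closed Reeb orbit. That orbit is contractible, which is impossible.
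\end{proof}

\end{document}
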